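\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\N{{\bf N}}
\def\F{{\bf F}}
\def\Lm{{\Lambda}}
\def\ep{{\epsilon}}
\def\ka{{\kappa}}
\def\CR{{\cal R}}
\def\cl{{\rm cr}}
\def\rk{{\rm rank}\,}
\def\Sq{{\rm Sq}}
\def\hb{\vrule height0.18cm width0.14cm $\,$}
\numberwithin{equation}{section}
\title{The number of closed geodesics on bumpy\\ positively curved Finsler $n$-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it We prove that a bumpy Finsler metric on $S^n$, $n\ge 3$, with reversibility $\lambda$ and flag curvature $(\frac{\lambda}{1+\lambda})^2<K\le 1$ has either exactly $2[\frac{n+1}{2}]$ or infinitely many prime closed geodesics. In the first case their lengths and mean indices have the same form as for a Katok metric.}
\end{abstract}

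\section{Introduction and the main result}

We begin with the terminology.

{\bf Definition 1.1.} {\it Let $F$ be a Finsler metric on a closed manifold. Its reversibility is $\lambda=\max\{F(-v)\,|\,F(v)=1\}$. For a closed geodesic $c:\R/\Z\to M$ we write $c^m(t)=c(mt)$ for its iterates, $L(c)$ for its length, $i(c)$ for its Morse index and $\hat i(c)=\lim_{m\to\infty}i(c^m)/m$ for its mean index. We call $c$ prime if it is not an iterate of a shorter closed geodesic. A prime $c$ is alternating if $i(c^2)-i(c)$ is odd. The metric is bumpy if no closed geodesic, prime or not, has $1$ as an eigenvalue of its linearized Poincar\'e map.}

Closed geodesics which differ by a shift of the parameter are identified.

In 1973, A. Katok \cite{Kat} found bumpy Finsler metrics on $S^n$ with exactly $2[\frac{n+1}{2}]$ prime closed geodesics. They have constant flag curvature $1$, and the lengths of these geodesics are $2\pi/(1\pm\ep_l)$, where $1\le l\le[\frac{n+1}{2}]$ (cf. \cite{Zi2}). D. V. Anosov \cite{Ano} conjectured that no Finsler metric on $S^n$ has fewer. Y. Long \cite{Lo2} conjectured that the number of prime closed geodesics, when finite, is also bounded from above in terms of $n$.

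Much is known about lower bounds. There are two closed geodesics on every Finsler $2$-sphere by V. Bangert and Y. Long \cite{BaL}, and on every bumpy Finsler $n$-sphere by H. Duan and Y. Long \cite{DuL} and H.-B. Rademacher \cite{Ra4}. In 2012, W. Wang \cite{Wan} proved Anosov's conjecture for bumpy metrics whose flag curvature satisfies
\begin{equation}\label{pinch}
\Big(\frac{\lambda}{1+\lambda}\Big)^2<K\le 1 .
\end{equation}
This hypothesis was weakened in \cite{DLW} and \cite{GGM}. For degenerate metrics satisfying (\ref{pinch}) we refer to \cite{DoD} and the references there.

Upper bounds are known for $n=2$. By \cite{HWZ} and \cite{CHP}, a bumpy Finsler $2$-sphere has two or infinitely many prime closed geodesics. These proofs are specific to flows in dimension three, and we know of no upper bound on $S^n$ with $n\ge3$ under (\ref{pinch}). The closest results in higher dimensions are due to E. \c Cineli, V. Ginzburg and B. G\"urel. They concern non-degenerate dynamically convex Reeb flows on star-shaped hypersurfaces in $\R^{2n}$, which have $n$ or infinitely many prime closed orbits if the hypersurface is centrally symmetric \cite{CG1} or if $n=3$ \cite{CG2}.

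Our main result determines the number of closed geodesics under a condition on the mean indices.

{\bf Theorem 1.2.} {\it Let $F$ be a bumpy Finsler metric on $S^n$, $n\ge3$, such that $\hat i(c)>n-1$ for every closed geodesic $c$. Then $F$ has either exactly $2[\frac{n+1}{2}]$ or infinitely many prime closed geodesics.

In the first case all closed geodesics have Morse index congruent to $n-1$ modulo $2$. Moreover, after a rescaling of $F$, the prime ones can be listed as $c_l^{\pm}$, $1\le l\le[\frac{n+1}{2}]$, with
$$ L(c_l^\pm)=\frac{2\pi}{1\pm\ep_l},\qquad \hat i(c_l^\pm)=\frac{2(n-1)}{1\pm\ep_l},\qquad 0\le\ep_l<1. $$}

By Lemma 2 of \cite{Ra3}, condition (\ref{pinch}) implies $\hat i(c)>n-1$. Hence we obtain

{\bf Corollary 1.3.} {\it Every bumpy Finsler metric on $S^n$, $n\ge3$, satisfying (\ref{pinch}) has either exactly $2[\frac{n+1}{2}]$ or infinitely many prime closed geodesics.}

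One part of the proof resembles an argument of Duan and Long \cite{DuL}. They assume that there is only one closed geodesic, and compare a mean index identity having exact coefficients with the Morse inequalities. The iterates are forced to fill the available degrees one at a time, and the integer parts of multiples of irrational numbers cannot keep up with this. We make a similar comparison for any finite number of closed geodesics. Theorem 5.4 gives the exact number of good iterates below almost every integer level, and the mean index identity is its leading term. Since sawtooth functions of irrational multiples are linearly independent, this count forces the reciprocal lengths to come in pairs.

For the exact count we must control the cancellations in the Morse complex. Here we follow E. Shelukhin \cite{She} and \cite{CG1} in playing the Smith inequality against recurrence. The argument of \cite{CG1} uses the vanishing of symplectic homology, which fails for $T^*S^n$. We replace it by a Smith inequality for the finite classes of one parity (Proposition 4.1), combined with multiplication by an invertible class in Rabinowitz Floer homology. The latter step is modelled on \cite{GiG} and \cite{KiS}. Closed geodesics with rational mean index need separate arguments, which are given in Section 6.

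We write $\N$ for the positive integers, $[x]$ and $\{x\}$ for the integer and fractional parts of $x$, $\Z_m$ for the cyclic subgroup of order $m$ in $S^1=\R/\Z$, and $\F_p$ for the field with $p$ elements. We put $\ka=2[\frac{n+1}{2}]$. Unless stated otherwise, homology has coefficients in $\F_p$ for a prime $p$. From now on we assume:

{\bf (F) The metric $F$ on $S^n$, $n\ge3$, is bumpy and has only finitely many prime closed geodesics $c_1,\ldots,c_r$. All of them satisfy $\hat i(c_l)>n-1$.}

\section{Critical modules of iterations of closed geodesics}

Let $\Lm$ be the space of $H^1$-loops in $S^n$, and set
$$ f(\gamma)=\Big(\int_{S^1}F(\dot\gamma)^2dt\Big)^{1/2},\qquad \Lm^t=\{\gamma\in\Lm\,|\,f(\gamma)<t\}. $$
The positive critical values of $f$ form the set $\Sigma=\{mL(c_l)\,|\,m\in\N,\ 1\le l\le r\}$. Levels used as superscripts are always taken to be regular values, and $s\pm$ stands for $s\pm\delta$ with $\delta>0$ small. The $S^1$-action induces an operator $\Delta$ of degree $1$ on the homology of every invariant pair. Reduced homology is taken relative to a constant loop.

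The map $\gamma\mapsto\gamma^p$ identifies $\Lm^t$ with the fixed point set of $\Z_p$ in $\Lm^{pt}$. By approximation with broken geodesics, each $\Lm^t$ is $\Z_p$-homotopy equivalent to a finite-dimensional $\Z_p$-manifold with finitely generated homology (cf. \cite{Ra2}).

An iterate $c^m$ of a prime closed geodesic is {\it good} if $i(c^m)-i(c)$ is even, and {\it bad} otherwise. The iteration formulae (cf. \cite{Lo1} and Section 4 of \cite{DuL}) show that $c^m$ is bad exactly when $c$ is alternating and $m$ is even, and that
\begin{equation}\label{index}
|i(c^m)-m\hat i(c)|<n-1 .
\end{equation}

{\bf Proposition 2.1.} (cf. \cite{Ra1}, \cite{Ra2}) {\it Let $V(c^m)$ be the negative space of $c^m$. It is a representation of $\Z_m$, and for $d\,|\,m$ its $\Z_d$-fixed subspace has dimension $i(c^{m/d})$. For $s\in\Sigma$ the ordinary and the equivariant (co)homology of $(\Lm^{s+},\Lm^{s-})$ are those of the wedge of the Thom spaces of $S^1\times_{\Z_m}V(c^m)$, taken over the iterates of length $s$.

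(i) A good iterate contributes $\Z$ to the integral homology in each of the degrees $i(c^m)$ and $i(c^m)+1$. The operator $\Delta$ maps the first group to the second by multiplication with $\pm m$.

(ii) A bad iterate contributes $\F_2$ in each of these two degrees if $p=2$, and nothing if $p$ is odd.}

We call an iterate {\it visible} if it is good or if $p=2$.

We use Smith theory in the following form. Here $u$ is the generator of $H^2(BS^1)$, which has degree $-2$ when it acts on homology.

{\bf Lemma 2.2.} {\it Let $\iota:X\to Y$ be an inclusion of regular sublevel sets in $\Lm$, possibly for different metrics. There are $\F_p[u]$-linear differentials $\delta=u\Delta+O(u^2)$ of degree $-1$ on $\tilde H_*(X)[u]$ and $\tilde H_*(Y)[u]$, and a chain map $\varphi=\iota_*+O(u)$ of degree $0$, with the following property. Over the field $\F_p(u)$, the map induced by $\varphi$ in homology is isomorphic to
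$$ \tilde H_*(X^{\Z_p})\otimes\F_p(u)\to\tilde H_*(Y^{\Z_p})\otimes\F_p(u), $$
by isomorphisms which preserve the parity of the degree.}

{\bf Proof.} The cochains of the Borel construction of $X$ form a differential graded $\F_p[u]$-module. Its minimal free model, the Hirsch--Brown model (cf. \cite{AlP}), is $\tilde H^*(X)[u]$. The differential of this model begins with the differential $u\Delta^*$ of the Serre spectral sequence. We take the dual complexes.

The circle bundle from the $\Z_p$-Borel construction to the $S^1$-Borel construction has Euler class $pu=0$. Hence $H^*_{\Z_p}$ is an extension of $H^{*-1}_{S^1}$ by $H^*_{S^1}$ for every invariant pair. Put $Z=X^{\Z_p}$. Since $H^*_{\Z_p}(X,Z)$ vanishes in high degrees, so does $H^*_{S^1}(X,Z)$. Thus restriction to $Z$ is an isomorphism over $\F_p(u)$.

Finally $H^*_{\Z_p}(Z)=H^*(Z)\otimes H^*(B\Z_p)$. Comparing Poincar\'e series, we see that the Serre spectral sequence for $H^*_{S^1}(Z)$ degenerates. Therefore the natural map
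$$ H^*_{S^1}(Z)\to H^*(Z)\otimes H^*(B\Z_p)\to H^*(Z)\otimes H^{\rm even}(B\Z_p)=H^*(Z)[u] $$
is an isomorphism. \hfill\hb

\section{The structure of $H_*(\Lm S^n;\F_p)$}

Let $J=\N$ if $n$ is odd or $p=2$. Otherwise let $J$ be the set of odd positive integers.

{\bf Theorem 3.1.} (cf. \cite{Zi1}, \cite{CJY}, \cite{Men}, \cite{GoH}, \cite{HiR}) {\it

(i) The space $\tilde H_*(\Lm)$ has a basis $\alpha_j,\beta_j$ $(j\in J)$ with $\deg\alpha_j=j(n-1)$ and $\deg\beta_j=j(n-1)+1$. If $n$ or $j$ is odd, these classes come from generators of infinite cyclic integral homology groups, and $\Delta\alpha_j=\pm j\beta_j$ holds over $\Z$. If $n$ and $j$ are even, then $\alpha_j$ is the Bockstein of $\beta_j$. For odd $n$ the integral homology is torsion free.

(ii) Let $W=\beta_2$ if $J=\N$, and $W=\beta_3$ otherwise. The Chas--Sullivan product with $W$ maps $\alpha_j,\beta_j$ to non-zero multiples of $\alpha_{j'},\beta_{j'}$, where $j'$ is the successor of $j$ in $J$.

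(iii) For the round metric and $2\pi k<t<2\pi(k+1)$, the reduced homology of the sublevel set at $t$ injects into $\tilde H_*(\Lm)$. The image is spanned by the $\alpha_j$ with $j\le2k$ and the $\beta_j$ with $j\le 2k+1$.}

In particular each $H_q(\Lm)$ has dimension at most one. For an invariant subset $X$ containing the constant loops, write
$$ \tilde H_*(X)=A(X)\oplus B(X), $$
where $A$ collects the degrees congruent to $n-1$ and $B$ those congruent to $n$ modulo $2$. Of the two classes $\alpha_j,\beta_j$, let $a_j$ be the one in $A(\Lm)$ and $b_j$ the one in $B(\Lm)$. So $(a_j,b_j)=(\alpha_j,\beta_j)$, except when $n$ and $j$ are even, in which case $(a_j,b_j)=(\beta_j,\alpha_j)$. In all cases
\begin{equation}\label{delta}
\Delta a_j=\pm j\,b_j .
\end{equation}
In the exceptional case both sides vanish, the left one for degree reasons.

A class $x\in H_*(\Lm)$ is {\it born at} $t$ if it comes from $H_*(\Lm^t)$. Its critical level $\cl(x)$ is the infimum of such $t$. A {\it finite class} of $\Lm^t$ is a non-zero element of the kernel of $H_*(\Lm^t)\to H_*(\Lm)$.

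{\bf Theorem 3.2.} (Theorem 1.1 of \cite{HiR}) {\it There is a number $\rho>0$, depending on $F$ and $p$, such that $\deg x-\rho\,\cl(x)$ is bounded on the non-zero homogeneous classes of $H_*(\Lm)$.}

We rescale $F$ so that $\rho=n-1$. For the moment this scaling may depend on $p$. Then
\begin{equation}\label{res}
|\cl(a_j)-j|\le C_0,\qquad |\cl(b_j)-j|\le C_0
\end{equation}
for a constant $C_0$. We call $c_l$ {\it resonant} if $\hat i(c_l)=(n-1)L(c_l)$. By (F), a resonant geodesic has length greater than $1$.

Suppose that $\deg x$ is large. Then $\cl(x)$ is the length of an iterate $c_l^m$ of index $\deg x$ or $\deg x-1$, and $m$ is large. By (\ref{index}) and Theorem 3.2, $m|\hat i(c_l)-(n-1)L(c_l)|$ is bounded independently of $x$. Therefore
\begin{equation}\label{carrier}
\text{\it if $\deg x$ is large, then $\cl(x)$ is a multiple of the length of a resonant $c_l$.}
\end{equation}

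Next let $\CR^t_*$, for $t\in\R$ with $|t|\notin\Sigma\cup\{0\}$, be the Rabinowitz Floer homology of the unit cotangent bundle of $F$ in the action interval $(-\infty,t)$. Let $\CR_*=\CR_*^\infty$ be the direct limit.

{\bf Theorem 3.3.} {\it

(i) {\rm (\cite{CiO}, Section 10)} There are associative products $\CR^s_i\otimes\CR^t_j\to\CR^{s+t}_{i+j-n}$ compatible with the maps of the direct system. There is a unit $1\in\CR^t_n$ for $t>0$, and multiplication by it is the map of the direct system.

(ii) {\rm (\cite{CFO}, \cite{CiO}, \cite{CHO})} For $0<t\le\infty$ there is an exact sequence, natural in $t$,
$$ \cdots\to H^{-q}(\Lm)\to H_q(\Lm^t)\to\CR^t_q\to H^{1-q}(\Lm)\to H_{q-1}(\Lm^t)\to\cdots. $$
The first map vanishes for $q\ne0$, and for $q=0$ it sends $1$ to $\chi(S^n)$ times the class of a constant loop. The map $H_*(\Lm)\to\CR_*$ is a ring homomorphism. Moreover $\CR^{-t}_q\cong H^{1-q}(\Lm,\Lm^t)$ for $0<t<\infty$, and the map from this group to $H^{1-q}(\Lm)$ is the restriction.

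(iii) {\rm (\cite{Ueb}, Section 2 of \cite{CHO}, \cite{COS})} The class $\Theta=\beta_3$ is invertible in $\CR_*$.}

The Floer theoretic part of (ii) is valid for every Liouville domain. The filtered isomorphism with loop space homology holds for Finsler metrics as it does for Riemannian ones (cf. \cite{AbS}, \cite{GoX}, \cite{COS}). No local coefficients are needed, because $S^n$ is spin.

We record three consequences of (ii) and (iii), for $t>0$ and $m\in\N$.
\begin{itemize}
\item We have $\CR^t_q=H_q(\Lm^t)$ for $q\ge2$, and $\CR^t_q\to\CR_q$ is onto for $q\le1$.
\item The kernels of $\CR^t\to\CR$ and of $H_*(\Lm^t)\to H_*(\Lm)$ are naturally isomorphic.
\item The class $\Theta^m$ spans $H_{n+2m(n-1)}(\Lm)$, and $\Theta^{-m}$ spans $H^{(2m-1)(n-1)}(\Lm)$. Therefore
\end{itemize}
\begin{equation}\label{lift}
\Theta^m\text{ lifts to }\CR^t\text{ if }t>\cl(b_{2m+1}),\qquad
\Theta^{-m}\text{ lifts to }\CR^{-t}\text{ if }t<\cl(a_{2m-1}).
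\end{equation}

{\bf Lemma 3.4.} {\it The levels $\cl(a_j)$ and $\cl(b_j)$ are non-decreasing in $j\in J$.}

{\bf Proof.} The class $W$ is invertible in $\CR$, and its inverse has degree at most $1$. So $W^{-1}$ lifts to $\CR^t$ for every $t>0$. Multiplying by such lifts, we find that $\cl(\alpha_j)$ and $\cl(\beta_j)$ are non-decreasing.

It remains to treat even $n$ and $p=2$. Then $b_j$ is obtained from $a_j$ by $\Delta$ or by the Bockstein, so $\cl(b_j)\le\cl(a_j)$. The pairs $a_j,b_{j+1}$ and $b_j,a_{j+1}$ each consist of two consecutive $\alpha$'s or two consecutive $\beta$'s. Hence $\cl(b_j)\le\cl(a_j)\le\cl(b_{j+1})\le\cl(a_{j+1})$. \hfill\hb

{\bf Lemma 3.5.} {\it Let $T\in2\N$ and $c>0$. Suppose that $\Theta^{T/2}$ and $\Theta^{-T/2}$ have lifts $\theta\in\CR^{T+c}$ and $\theta'\in\CR^{-T+c}$ with $\theta\theta'=1$ in $\CR^{2c}$. Let $s>0$ and $s'\ge s+c$. If all finite classes of $\Lm^{s+c}$ vanish in $\Lm^{s'}$, then all finite classes of $\Lm^{T+s}$ vanish in $\Lm^{T+s'+c}$.}

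{\bf Proof.} Let $x\in\CR^{T+s}$ vanish in $\CR$. Then $\theta'x\in\CR^{s+c}$ vanishes in $\CR$, and hence in $\CR^{s'}$. So $\theta\theta'x$, which is the image of $x$, vanishes in $\CR^{T+s'+c}$. \hfill\hb

{\bf Lemma 3.6.} {\it There is a constant $C$ such that, for every $t$, all finite classes of $\Lm^t$ vanish in $\Lm^{t+C}$. The dimension of the kernel of $H_*(\Lm^t)\to H_*(\Lm)$ is bounded in $t$.}

{\bf Proof.} By (\ref{res}) and (\ref{lift}) there is a $c$ such that the lifts $\theta,\theta'$ exist for all large $T$. Their product differs from $1$ by an element of the kernel of $H_n(\Lm^{2c})\to H_n(\Lm)$. This kernel is finite-dimensional, so after enlarging $c$ once we have $\theta\theta'=1$ for all large $T$. The finite classes of the sets $\Lm^{s+c}$ with $0<s\le2$ all vanish at one level $s'$. Lemma 3.5 gives the first statement.

The kernel is therefore a quotient of $H_*(\Lm^{t+C},\Lm^t)$, whose dimension is bounded by (F) and Proposition 2.1. \hfill\hb

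The last lemma of this section is used only in Case 3 of Step 3 in Section 6.

{\bf Lemma 3.7.} {\it Let $n$ be even, $p=2$, $j\equiv4\pmod 8$ and $D=j(n-1)$. There is a class $\omega\in H^D_{S^1}(\Lm)$ with non-zero image in $H^D(\Lm)$ such that
$$ \Sq^2\omega=u\omega,\qquad \Sq^2\Sq^1\omega=u\,\Sq^1\omega. $$}

{\bf Proof.} By \cite{Coh} and \cite{CaC}, $\Lm$ is weakly equivalent, by an equivariant map, to an $S^1$-space $P$ with an invariant filtration $P_0\subset P_1\subset\cdots$. Here $P_0$ is a point, $P_j/P_{j-1}\simeq S^1_+\wedge_{\Z_j}(S^{n-1})^{\wedge j}$, and the filtration splits stably when the action is forgotten.

Thus $H^*_{S^1}(P_j,P_{j-1})$ is the cohomology of the Thom space over $B\Z_j$ of $n-1$ copies of the regular representation. Let $U$ be its Thom class. We have $H^*(B\Z_j)=\F_2[u,x]/(x^2)$ with $\deg x=1$. The regular representation has total Stiefel--Whitney class $(1+x)\prod_{0<l<j/2}(1+lu)$. Since $j/2\equiv2\pmod4$ and $n-1$ is odd, our bundle has $w_1=x$ and $w_2=u$. Hence $\Sq^1U=xU$, $\Sq^2U=uU$ and $\Sq^2(xU)=uxU$.

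The groups $H^q_{S^1}(P,P_j)$ vanish for $q<D+n-1$. So $U$ extends to $\omega\in H^D_{S^1}(P,P_{j-1})$, and the first relation holds. The second one holds for the same reason if $n\ge6$. If $n=4$, the difference of its two sides comes from $H^{D+3}_{S^1}(P,P_j)=\F_2$, which injects into $H^{D+3}(P)$. Its image there is $\Sq^2$ of a class of degree $D+1$, and this vanishes by the stable splitting. \hfill\hb

\section{A Smith inequality for finite classes}

Let $a(t)$ and $b(t)$ be the numbers of classes $a_j$ and $b_j$ born at $t$, and set
$$ N(t)=\dim\ker\big(A(\Lm^t)\to A(\Lm)\big)=\dim A(\Lm^t)-a(t). $$

{\bf Proposition 4.1.} {\it We have $N(pt)\ge N(t)$. If equality holds, then for every $j\in J$:

(i) if $a_j$ is born at $t$, then $a_{pj}$ is born at $pt$;

(ii) if $b_{pj}$ is born at $pt$, then $b_j$ is born at $t$.

Moreover $\Delta$ vanishes on $B(\Lm)$.}

{\bf Proof.} Let $X=\Lm^{pt}$. Let $Y\supset X$ be the sublevel set of the round metric at $2\pi pk+1$, with $k$ large. We apply Lemma 2.2 and take all ranks over $\F_p(u)$. Subscripts $A$ and $B$ denote restrictions to the two parities. We use repeatedly that the rank of a matrix over $\F_p[u]$ is at least the rank of its reduction modulo $u$.

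By (\ref{delta}), $\rk\delta^Y_A$ is at least the number of $j\in J$ with $j\le2pk$ and $p\nmid j$. By Theorem 3.1 (iii), this number equals $\dim A(Y)-\dim A(Y^{\Z_p})$. By Lemma 2.2, that difference equals $\rk\delta_A^Y+\rk\delta^Y_B$. Hence
\begin{equation}\label{rankY}
\delta_B^Y=0,\qquad \rk\delta^Y_A=\rk\Delta|_{A(Y)} .
\end{equation}
In particular $\Delta$ vanishes on $B(\Lm)$.

The homology of $Y^{\Z_p}$ injects into that of $\Lm$. So Lemma 2.2 and (\ref{rankY}) give
\begin{equation}\label{smith}
N(t)=\dim(\ker\delta^X_A\cap\ker\varphi_A)-\rk\delta_B^X\le\dim\ker\varphi_A\le N(pt).
\end{equation}
Suppose that equality holds. Then $\delta_B^X=0$ and $\rk\varphi_A=a(pt)$. Let $a'$ and $b'$ be the numbers of $j\in J$ for which $a_{pj}$, respectively $b_{pj}$, is born at $pt$.

The map $\varphi_A$ sends $\ker\delta^X_A$ into $\ker\delta_A^Y$. The reduction of $u^{-1}\delta_A^Y\varphi_A$ is $\Delta\iota_*$, which has rank $a(pt)-a'$ by (\ref{delta}). Therefore
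$$ a(t)\le\rk\varphi_A-\rk(\delta^Y_A\varphi_A)\le a'. $$
Since $\delta_B^X=0$, every element of $B(X)[u]$ is a cycle. The block matrix $(\varphi_B,\,u^{-1}\delta^Y_A)$ reduces to $(\iota_*,\,\Delta)$, whose rank is $b'+\rk\Delta|_{A(Y)}$. By (\ref{rankY}),
$$ b(t)=\rk(\varphi_B,\,\delta_A^Y)-\rk\delta_A^Y\ge b'. $$
By Lemma 3.4, the four sets counted by $a(t),a',b(t),b'$ are initial segments of $J$. This proves (i) and (ii). \hfill\hb

By Lemma 3.6 the function $N$ has a maximum $N_{\max}$.

{\bf Lemma 4.2.} {\it Suppose $N(t)=N_{\max}$. Then $a_j$ is not born at $t$ if $j>t$, and $b_j$ is born at $t$ if $j<t$.}

{\bf Proof.} Moving $t$ slightly, we may assume that all $p^kt$ are regular values. Then $N(p^kt)=N_{\max}$ for all $k$, and we can apply Proposition 4.1 repeatedly.

If $a_j$ is born at $t$, then $p^kj-C_0\le p^kt$ for all $k$ by (\ref{res}), and so $j\le t$. If $j<t$, then $b_{p^kj}$ is born at $p^kt$ for large $k$, and so $b_j$ is born at $t$. \hfill\hb

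An {\it $\ep$-return time} is an even integer $T>0$ whose distance from $L(c_l)\Z$ is less than $\ep$ for every $l$. By the recurrence of translations on a torus, the $\ep$-return times form an infinite set with bounded gaps.

{\bf Theorem 4.3.} {\it For every prime $p$ the following hold.

(i) $N(t)=0$ for all $t$.

(ii) For all $j\in J$ we have $p\,\cl(b_j)\le\cl(b_{pj})$, $\ \cl(a_{pj})\le p\,\cl(a_j)$ and
\begin{equation}\label{pin}
\cl(b_j)\le j\le\cl(a_j).
\end{equation}

(iii) Suppose that $\Lm^s$ has no finite class. If $\ep$ is small enough, then $\Lm^{T+s}$ has no finite class for every sufficiently large $\ep$-return time $T$.}

{\bf Proof.} Let $\ell>1$ be the minimum of $2$ and the lengths of the resonant $c_l$. Let $s$ be as in (iii). Choose $\ep<\ell-1$ such that $5\ep$ is smaller than every $L(c_l)$ and smaller than the distance from $s$ to $\Sigma\cup\{0\}$.

We first prove (iii) for large $\ep$-return times $T$ such that $N=N_{\max}$ on $(T-2,T+2)$. By (\ref{carrier}), no class of large degree has its critical level in
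$$ (T+\ep,\,T+\ell-\ep)\quad\text{or}\quad(T-\ell+\ep,\,T-\ep). $$
These intervals contain $T+1$ and $T-1$ respectively. Lemma 4.2 gives $\cl(b_{T+1})\le T+1$ and $\cl(a_{T-1})\ge T-1$. Hence
$$ \cl(b_{T+1})\le T+\ep,\qquad \cl(a_{T-1})\ge T-\ep . $$

By (\ref{lift}), the lifts $\theta,\theta'$ of Lemma 3.5 exist with $c=2\ep$. The group $\CR_n^{4\ep}=H_n(S^n)$ injects into $\CR$, so $\theta\theta'=1$. The set $\Lm^{s+2\ep}$ has no finite class. By Lemma 3.5, all finite classes of $\Lm^{T+s}$ vanish in $\Lm^{T+s+4\ep}$. But $[T+s,T+s+4\ep]$ contains no critical value. Hence $\Lm^{T+s}$ has no finite class.

The function $N$ equals $N_{\max}$ on some interval $I$. By Proposition 4.1 it equals $N_{\max}$ at all regular values in $p^kI$, for every $k$. The lengths of these intervals tend to infinity, so return times $T$ as above exist. For small $s$ the set $\Lm^s$ retracts to the constant loops and has no finite class. Thus $N_{\max}=N(T+s)=0$, which is (i).

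Now the condition $N=N_{\max}$ holds everywhere. This gives (iii) in general, and (ii) follows from Proposition 4.1 and Lemma 4.2. \hfill\hb

For $s\in\Sigma$ write $H_*(\Lm^{s+},\Lm^{s-})=C_A\oplus C_B$ according to parity. Each visible iterate of length $s$ contributes one generator to each summand. Since $N=0$, we have the exact sequence
\begin{equation}\label{exact}
0\to A(\Lm^{s-})\to A(\Lm^{s+})\to C_A\to B(\Lm^{s-})\to B(\Lm^{s+})\to C_B\to0 .
\end{equation}
Moreover $\Delta$ vanishes on every $B(\Lm^t)$, because it vanishes on $B(\Lm)$ and $A(\Lm^t)$ injects into $A(\Lm)$.

{\bf Corollary 4.4.} {\it Every prime closed geodesic $c$ satisfies $i(c)\equiv n-1\pmod2$ and is resonant.}

{\bf Proof.} By (\ref{exact}), $\Delta$ vanishes on $C_B$. By Proposition 2.1 (i), it does not vanish on the generator of degree $i(c)$ contributed by $c$. So this generator lies in $C_A$.

Suppose $\sigma=\hat i(c)/L(c)\ne n-1$. By Lemma 3.6, no finite class of $\Lm^t$ comes from $\Lm^{t-C}$. By (\ref{index}), the degree of a homogeneous finite class is therefore within bounded distance of $\sigma_lt$, for one of the ratios $\sigma_l=\hat i(c_l)/L(c_l)$. For large $t$ the ranges of degrees belonging to different ratios are disjoint. Let $N_\sigma(t)$ be the dimension of the kernel of $H_*(\Lm^t)\to H_*(\Lm)$ in the range belonging to $\sigma$.

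Consider a large $s\in\Sigma$. By Theorem 3.2, no class of $\Lm$ with degree in this range has critical level $s$. By (\ref{exact}), each visible iterate of length $s$ and ratio $\sigma$ thus kills one finite class and creates another. So $N_\sigma$ is eventually constant. It is positive just above the length of a large odd iterate of $c$. This contradicts Theorem 4.3 (iii). \hfill\hb

\section{An exact mean index identity}

By Corollary 4.4 our scaling of $F$ does not depend on $p$, and
$$ L(c_l)=\frac{\hat i(c_l)}{n-1}>1\qquad(1\le l\le r). $$
Good iterates have index congruent to $n-1$ modulo $2$, and bad ones have index congruent to $n$.

By Proposition 2.1 the Euler characteristic of $\Lm^t$ does not depend on $t$. Hence $\dim B(\Lm^t)=\dim A(\Lm^t)+1=a(t)+1$, and
\begin{equation}\label{fin}
\dim\ker\big(H_*(\Lm^t)\to H_*(\Lm)\big)=a(t)+1-b(t).
\end{equation}

{\bf Lemma 5.1.} {\it The number of visible iterates of length $s$ is at most $1$ if $s\notin J$, and at most $2$ if $s\in J$.}

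{\bf Proof.} By (\ref{exact}) and (\ref{fin}), this number is
\begin{equation}\label{count}
\dim C_A\le\big(a(s+)-a(s-)\big)+\big(a(s-)+1-b(s-)\big)=a(s+)+1-b(s-).
\end{equation}
Now apply (\ref{pin}). \hfill\hb

{\bf Lemma 5.2.} {\it Let $J=\N$, and let $j\in\Sigma\cap\N$ with $j(n-1)$ even. Then $a(j-)=j-1$ and $b(j+)=j$.

If there is exactly one visible iterate of length $j$, then the level $j$ has one of the following three types.

{\rm (I)} $\cl(b_j)<j=\cl(a_j)$. Equivalently, $\Lm^{j-}$ has no finite class.

{\rm (II)} $\cl(b_j)=j<\cl(a_j)$. Equivalently, $\Lm^{j+}$ has no finite class.

{\rm (III)} $\cl(b_j)=j=\cl(a_j)$.

If there are two visible iterates of length $j$, then $\cl(b_j)=j=\cl(a_j)$. In this case $\Lm^{j-}$ and $\Lm^{j+}$ each have one finite class up to scalars, and that of $\Lm^{j-}$ vanishes in $\Lm^{j+}$.}

{\bf Proof.} By (\ref{pin}) and (\ref{fin}) we have $a(j+)\ge b(j+)-1\ge j-1$, so $\cl(a_{j-1})\le j$. The class $a_{j-1}$ has degree $(j-1)(n-1)$. By (\ref{index}), an iterate of length $j$ has a larger index. Hence $\cl(a_{j-1})<j$.

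Similarly $b_{j+1}$ has degree $(j+1)(n-1)+1$, while iterates of length at most $j$ have index less than $(j+1)(n-1)$. Hence $\cl(b_{j+1})>j$. Together with (\ref{pin}), this gives the values of $a(j-)$ and $b(j+)$.

The remaining statements follow from (\ref{fin}) and (\ref{count}). \hfill\hb

Let $G(t)$ be the number of good iterates of length less than $t$. It does not depend on $p$.

{\bf Lemma 5.3.} {\it Let $J=\N$. Suppose that $a(t)=j-1$ and $b(t)\ge j-1$. Then $B(\Lm^t)$ has a homogeneous basis consisting of lifts of $b_1,\ldots,b_{j-1}$ and one further class. If this class has degree $\gamma$, then
$$ G(t)=\frac{(j-1)\ka}{2}+\frac{\gamma-\deg b_j}{2}. $$}

{\bf Proof.} Let $X(t)$ be the sum of the degrees of a basis of $B(\Lm^t)$, minus the corresponding sum for $A(\Lm^t)$. For small $t$ we have $X(t)=n$.

Suppose that there are $g$ good and $g'$ visible bad iterates of length $s$. The sum of the degrees in $C_B$ exceeds that in $C_A$ by $g-g'$. The connecting map in (\ref{exact}) lowers degrees by one and has rank $g+g'-(a(s+)-a(s-))$. So $X$ increases at $s$ by $2g-(a(s+)-a(s-))$. Therefore
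$$ n+2G(t)-(j-1)=X(t)=\gamma+\sum_{i<j}(\deg b_i-\deg a_i). $$
If $\gamma=\deg b_j$, the right side equals $j(n-1)+j$ for odd $n$, and $j(n-1)+1$ for even $n$. In both cases this gives $2G(t)=(j-1)\ka$. The general formula follows. \hfill\hb

Call $\nu_l=1/L(c_l)\in(0,1)$ the {\it frequency} of $c_l$, and define
$$ e(\nu)=\#\{l\,|\,\nu_l=\nu\}-\#\{l\,|\,c_l\text{ is alternating and }\nu_l=2\nu\}. $$
Put $\psi(x)=\frac12-\{x\}$ for $x\notin\Z$, and $\psi(x)=0$ for $x\in\Z$. This is an odd periodic function. For $j\in\N$ set
$$ h(j)=\frac{G(j-)+G(j+)}{2}-\frac{(j-1)\ka}{2},\qquad \Phi(j)=\sum_{\nu\ {\rm irrational}}e(\nu)\psi(j\nu). $$
By Lemma 5.3, when the only visible iterate of length $j$ is good, we have
\begin{equation}\label{types}
h(j)=\tfrac12\ \text{ in type (I)},\qquad h(j)=-\tfrac12\ \text{ in type (II)}.
\end{equation}

Let $\Gamma\subset\R/\Z$ be the group generated by the numbers $\nu_l/2$. Fix a multiple $Q$ of $8$ which annihilates the torsion of $\Gamma$, and a basis $\tau=(\tau_1,\ldots,\tau_d)$ of the free abelian group $Q\Gamma$. By Weyl's theorem the sequence $i\tau$, $i\in\N$, is equidistributed in the torus $T^d$. For each $j$ we can write
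$$ \Phi(j+Qi)=\Phi_j(i\tau), $$
where $\Phi_j$ is a piecewise linear function on $T^d$ with mean zero. Whether an integer $j$ lies in $\Sigma$ depends only on $j$ modulo $Q$.

{\bf Theorem 5.4.} {\it We have $h(j)=0$ for every $j\in\N\setminus\Sigma$. Moreover
\begin{equation}\label{mean}
\sum_\nu e(\nu)\nu=\frac\ka2,\qquad \sum_\nu e(\nu)=\ka,\qquad h(j)=\sum_\nu e(\nu)\psi(j\nu)\quad(j\in\N).
\end{equation}
For $j\in\N\setminus\Sigma$, the rational and the irrational $\nu$ each contribute zero to the last sum.}

{\bf Proof.} Take $p=2$ and $j\notin\Sigma$. By (\ref{pin}) we have $a(j)\le j-1$ and $b(j)\ge j$. By (\ref{fin}) both are equalities. Lemma 5.3 gives $h(j)=0$.

On the other hand, counting the good iterates directly gives, for all $j\in\N$,
$$ h(j)=\sum_\nu e(\nu)\Big(j\nu-\frac12+\psi(j\nu)\Big)-\frac{(j-1)\ka}2 . $$
Since all lengths exceed $1$, no $j\equiv\pm1\pmod Q$ lies in $\Sigma$. Letting such $j$ tend to infinity gives the first identity in (\ref{mean}). Averaging over these two residue classes gives the second, and the third follows.

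Finally, on a residue class modulo $Q$ the rational terms are constant and the irrational terms have mean zero. This proves the last statement. \hfill\hb

The first identity in (\ref{mean}) is the mean index identity of \cite{Ra1}, in the form of Theorem 5.3 of \cite{DuL}, with all its terms now of the same sign.

{\bf Lemma 5.5.} {\it Let $w$ be a finitely supported integer valued function on the irrational elements of $\R/\Z$, and let $\Psi(j)=\sum_\nu w(\nu)\psi(j\nu)$.

(i) If $\Psi(j)=0$ for all $j\in\N$, then $w(\nu)=w(-\nu)$ for all $\nu$.

(ii) Suppose that $\Psi(j)=0$ for all odd $j$. Suppose also that there is a sign $\eta$ with $\Psi(2j)=\eta\Psi(j)$ for all $j\equiv2\pmod4$. Then $\Psi(2)\in\Z$.}

{\bf Proof.} As $\psi$ is odd, we may move the weight at $-\nu$ to $\nu$ with the opposite sign. So we may assume that the support of $w$ contains no pair $\nu,-\nu$.

By equidistribution and the Fourier series of $\psi$, the mean value over $j$ of $\psi(j\nu)e^{-2\pi ij\theta}$ is $1/(2\pi im)$ if $\theta=m\nu$ with $m\ne0$, and is zero otherwise. Suppose $w\ne0$. Choose $\nu$ in the support which is not, modulo torsion, of the form $m\nu'$ with $\nu'$ in the support and $|m|\ge2$. Then the Fourier coefficient of $\Psi$ at $\nu$ is $w(\nu)/2\pi i\ne0$. This proves (i).

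Under the hypothesis of (ii), the coefficients of $\Psi$ at $\nu$ and $\nu+\frac12$ agree. After moving weight as above, we get $w(\nu+\frac12)=w(\nu)$. The sequence
$$ \psi(j\nu)+\psi\big(j(\nu+\tfrac12)\big)-\psi(2j\nu) $$
vanishes for odd $j$. For even $j$ it equals $S(j\nu)$, where $S(x)=2\psi(x)-\psi(2x)$. Subtracting $w(\nu)$ times this sequence lowers $\sum|w|$. By induction,
$$ \Psi(j)=\sum_ln_lS(j\mu_l)\qquad\text{for even }j, $$
with integers $n_l$ and irrational $\mu_l$. The function $S$ equals $\pm\frac12$ outside $\frac12\Z$, and its Fourier series has only odd harmonics.

Choose $Q$ and $\tau$ as before, now for the group generated by the $\mu_l$. Write $Q\mu_l=\langle\chi_l,\tau\rangle$ with $\chi_l\in\Z^d\setminus\{0\}$. The hypothesis for $j=2+Qi$ gives, for almost all $x\in T^d$,
$$ \sum_ln_lS\big(\langle2\chi_l,x\rangle+4\mu_l\big)=\eta\sum_ln_lS\big(\langle\chi_l,x\rangle+2\mu_l\big). $$
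Let $v(\chi)$ be the largest $k$ with $\chi\in2^k\Z^d$, and let $M_k$ be the sum of the $n_l$ with $v(\chi_l)=k$. We keep on both sides only the Fourier modes with $v=k$. This retains the terms with $v(\chi_l)=k-1$ on the left and those with $v(\chi_l)=k$ on the right. Their values lie in $\frac12M_{k-1}+\Z$ and $\frac12M_k+\Z$ respectively, where $M_{-1}=0$. Hence all $M_k$ are even. So $\sum n_l$ is even, and $\Psi(2)\in\Z$. \hfill\hb

\section{Proof of Theorem 1.2}

We keep the assumption (F). Theorem 5.4 shows that $\Phi(j)=0$ for $j\notin\Sigma$. The first three steps prove that $\Phi$ vanishes identically.

{\bf Step 1.} {\it The prime closed geodesics with rational length are as in one of the following cases.

{\rm (R0)} There is none.

{\rm (R1)} There is exactly one, $y$. It is not alternating and has length $2$.

{\rm (R2)} There are exactly two. They are not alternating and have frequencies $\nu$ and $1-\nu$.

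{\rm (R3)} There are exactly two, an alternating $y$ of length $2$ and a non-alternating $z$ of length $4$.

In each case $h(j)=\Phi(j)$ for all $j\in\N$.}

Each of these geodesics has an iterate of length $Q$. By Lemma 5.1 with $p=2$, there are at most two of them. We apply the last statement of Theorem 5.4 with $j=1$. A non-alternating geodesic of frequency $\nu$ contributes $\frac12-\nu$ to the rational part of the sum. An alternating one of frequency $2\mu$ contributes $-\mu$. The contributions add up to zero.

So we are in case (R0), (R1) or (R2), or there is one geodesic of each kind and $\nu+\mu=\frac12$. In this last case suppose $2\notin\Sigma$. Then $2\mu\ne\frac12$, and the rational part for $j=2$ is
$$ \psi(2\nu)+\psi(4\mu)-\psi(2\mu)=\psi(4\mu)-2\psi(2\mu)=\pm\tfrac12 . $$
This contradicts Theorem 5.4, so $2\in\Sigma$. As $\nu<\frac12$, this forces $2\mu=\frac12$, and we obtain (R3).

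In all four cases the rational part of the last sum in (\ref{mean}) vanishes for every $j$. Hence $h=\Phi$.

{\bf Step 2.} {\it When $n$ is odd, (R1) and (R3) do not occur, and $\Phi=0$.}

There is nothing to prove in case (R0).

{\it Case 1. (R1) or (R3) holds.}

Let $j\equiv2\pmod4$. The only iterate of length $j$ is $y^{j/2}$, and its multiplicity is odd. Take $p=2$, and suppose that the level $j$ has type (III). Then lifts $\tilde a,\tilde b\in H_*(\Lm^{j+})$ of $a_j,b_j$ map to the two generators of $H_*(\Lm^{j+},\Lm^{j-})$. By Proposition 2.1 (i), the class $\tilde b-\Delta\tilde a$ comes from $\Lm^{j-}$. Its image in $H_*(\Lm)$ is $b_j$, since $\Delta a_j=0$. This contradicts $\cl(b_j)=j$.

So the type is (I) or (II), and $h(j)=\pm\frac12$ by (\ref{types}). The function $\Phi_2$ has mean zero. It therefore equals $-h(2)$ on some non-empty open set $O\subset T^d$.

Let $s=2-$ if the level $2$ has type (I) over $\F_2$, and $s=2+$ otherwise. Then $H_*(\Lm^s)\to H_*(\Lm)$ is injective over $\F_2$. Since $H_*(\Lm;\Z)$ is torsion free, this map is injective over the rationals, and hence over $\F_q$ for all large primes $q$. Fix such a prime with $q\equiv1\pmod Q$, so large that $qO=T^d$. From now on we use coefficients in $\F_q$.

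Let $j=2+Qi$ and $T=qj-2=Q(qi+i_0)$, where $i_0=2(q-1)/Q$. Since $qO=T^d$, there are arbitrarily large $i$ such that $i\tau\in O$ and $(qi+i_0)\tau$ is as close to $0$ as we like. Then $T$ is an $\ep$-return time, with $\ep$ as small as we like.

By Theorem 4.3 (iii), $\Lm^{T+s}$ has no finite class. There is no critical value strictly between $T+s$ and $T+2=qj$. So the level $qj$ has type (I) if $s=2-$, and type (II) if $s=2+$. By Theorem 4.3 (ii), the level $j$ has the same type. Hence $h(j)=h(2)$ by (\ref{types}). But $i\tau\in O$ gives $h(j)=-h(2)$, a contradiction.

{\it Case 2. (R2) holds.}

Let $j\in\Sigma\cap\N$ and $D=j(n-1)$. There are two iterates of length $j$. Both are good, and their multiplicities are $j\nu$ and $j(1-\nu)$. Let $p$ be a prime which divides the denominator of $\nu$. Then both multiplicities have smaller $p$-adic valuation than $j$.

By Lemma 5.2, $\tilde H_*(\Lm^{j+})$ has dimension $2j+1$ over every prime field of positive characteristic. Hence $H_*(\Lm^{j+};\Z)$ is free. Since $\cl(a_j)=j$, one of the two iterates, say $c^k$, has index $D$.

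Suppose that the other one has index $D'\ne D$, so that $|D'-D|\ge2$. The finite class of $\Lm^{j+}$ then has degree $D'+1$. Consider, in the degrees $D$ and $D+1$, the maps
$$ H_*(\Lm;\Z)\longleftarrow H_*(\Lm^{j+};\Z)\longrightarrow H_*(\Lm^{j+},\Lm^{j-};\Z). $$
All these groups are infinite cyclic. The maps are isomorphisms modulo $p$, because $a_j$ and $b_j$ have critical level $j$. They commute with $\Delta$, which is multiplication by $\pm j$ on the left and by $\pm k$ on the right. So $j$ and $k$ have the same $p$-adic valuation, a contradiction.

Thus both iterates have index $D$, and the finite class of $\Lm^{j-}$ has degree $D-1$. Lemma 5.3 gives $G(j-)=(j-1)\ka/2-1$. Hence $h(j)=0$.

{\bf Step 3.} {\it When $n$ is even, only (R0) occurs, and so $\Phi=0$.}

{\it Case 1. (R2) holds.}

There are two good iterates of length $Q$. For odd $p$ we have $Q\notin J$, so this contradicts Lemma 5.1.

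In the other two cases we take $p=2$. The integers in $\Sigma$ are the even ones, so $\Phi(j)=0$ for odd $j$.

Suppose that $j$ is even and that the only iterate of length $j$ is good. Its generator in $C_A$ has lower degree than its generator in $C_B$, whereas $\deg a_j=\deg b_j+1$. So type (III) is impossible, and $h(j)=\pm\frac12$. In type (I) the iterate has index $\deg a_j$, and in type (II) it has index $\deg b_j-1$. In both types
\begin{equation}\label{ind}
\text{the index of this iterate is }\ j(n-1)+2h(j).
\end{equation}
This applies to $j=2$ in (R1) and in (R3), so $\Phi(2)\notin\Z$. We shall contradict Lemma 5.5 (ii).

{\it Case 2. (R1) holds.}

Every even level has type (I) or (II). By Theorem 4.3 (ii), an even level $j$ has the same type as $2j$. Hence $\Phi(2j)=\Phi(j)$ for all even $j$, which contradicts Lemma 5.5 (ii).

{\it Case 3. (R3) holds.}

Let $j\equiv4\pmod8$, $D=j(n-1)$ and $k=j/2$. The iterates of length $j$ are the bad iterate $y^k$ and the good iterate $z^{j/4}$.

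{\it Claim: If $h(j)>0$, then $h(j)=\frac12$ and $h(k)=-\frac12$.}

Let $\gamma$ be the degree of the finite class of $\Lm^{j-}$. Lemma 5.3 gives $2h(j)=\gamma-D+1$, so $\gamma\ge D$. By Lemma 5.2, the generators of $C_A$ have degrees $D+1$ and $\gamma+1$, and one generator of $C_B$ has degree $D$. The generator of $C_B$ which belongs to $z^{j/4}$ lies one degree above its generator in $C_A$, so it has degree at least $D+2$. It follows that $i(y^k)=D$ and $i(z^{j/4})=\gamma+1$. So the finite class of $X=\Lm^{j+}$ has degree $\gamma+2\ge D+2$.

Let $U\in H^D_{S^1}(X,\Lm^{j-})$ be the Thom class of $y^k$. Since $k\equiv2\pmod4$, we have $H^*(B\Z_k)=\F_2[\vartheta]$ with $u=\vartheta^2$. By Proposition 2.1, $V(y^k)$ has total Stiefel--Whitney class $(1+\vartheta)^m$, where by (\ref{ind})
$$ m=i(y^k)-i(y^{k/2})=D/2-2h(k). $$
As $D/2\equiv2\pmod4$, the number $m$ is odd, and $m\equiv3\pmod4$ exactly when $h(k)=-\frac12$. Therefore $\Sq^1U=\vartheta U$ and
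\begin{equation}\label{sq}
\Sq^2U=\binom m2uU,\qquad \Sq^2\Sq^1U=\binom{m+1}2u\,\Sq^1U .
\end{equation}

We now regard $U$ as a class in $H^D_{S^1}(X)$, and write $\bar x$ for the image of an equivariant class $x$ in $H^*(X)$. We use the Gysin sequence in two ways. If $\bar x=0$, then $x$ is a multiple of $u$. If $ux=0$, then $\bar x$ lies in the image of $\Delta^*$.

The group $H^D(X)$ is one-dimensional. It is spanned by $\bar U$, and also by the image of the class $\omega$ of Lemma 3.7. Hence $\omega|_X=U+uw$ for some $w\in H^{D-2}_{S^1}(X)$.

We have $\bar w=0$. Indeed $H_{D-2}(X)$ vanishes unless $n=4$. For $n=4$ it is spanned by a lift of $b_{j-1}$, which lies in the image of $\Delta$, whereas $\Delta^*\bar w=0$.

For every $x$ we have $\Sq^1(ux)=u\,\Sq^1x$ and $\Sq^2(ux)=u^2x+u\,\Sq^2x$. So Lemma 3.7 and (\ref{sq}) show that $u$ annihilates both
$$ \Big(\binom m2+1\Big)U+\Sq^2w\qquad\text{and}\qquad\Big(\binom{m+1}2+1\Big)\Sq^1U+\Sq^2\Sq^1w . $$
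Consequently
$$ \Big(\binom m2+1\Big)\bar U\in\Delta^*H^{D+1}(X),\qquad \Big(\binom{m+1}2+1\Big)\Sq^1\bar U\in\Delta^*H^{D+2}(X). $$

The first of these two groups is zero, because $\Delta$ vanishes on $B(X)$. Hence $\binom m2$ is odd, which means $m\equiv3\pmod4$ and $h(k)=-\frac12$. Then $\binom{m+1}2$ is even. Moreover $\Sq^1\bar U\neq0$, because $a_j$ is born at $j+$ and has Bockstein $b_j$. So $H^{D+2}(X)\ne0$. No $b_i$ has degree $D+2$, so this is the degree of the finite class. Thus $\gamma=D$ and $h(j)=\frac12$, and the claim is proved.

For every $j\equiv4\pmod 8$ the number $h(j)$ lies in $\frac12+\Z$, so it is not zero. Suppose $h(j)<0$. By equidistribution we can choose $k'\equiv-k\pmod Q$ such that $k'\nu$ is arbitrarily close to $-k\nu$ for all $\nu$ in the support of $e$. The function $\psi$ is odd and is continuous at irrational points, and $\Phi=h$ takes values in $\frac12\Z$. Hence $\Phi(k')=-\Phi(k)$ and $\Phi(2k')=-\Phi(j)$. The claim for $2k'$ now gives $h(j)=-\frac12$ and $h(k)=\frac12$.

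Therefore $\Phi(2k)=-\Phi(k)$ for all $k\equiv2\pmod4$. This contradicts Lemma 5.5 (ii).

{\bf Step 4.} {\it There is no alternating prime closed geodesic.}

By Steps 1--3 we are in case (R0) or (R2), and $\Phi=0$. In particular no alternating geodesic has rational length. Lemma 5.5 (i) gives
\begin{equation}\label{sym}
e(\nu)=e(1-\nu)\qquad\text{for all irrational }\nu\in(0,1).
\end{equation}

Suppose that $c$ is alternating, with frequency $2\nu$. Then $\nu<\frac12$ is irrational. No prime closed geodesic has frequency $\nu$. Such a geodesic would have the same irrational length as $c^2$, contrary to Lemma 5.1 with $p=2$. Hence $e(\nu)<0$. But all frequencies are less than $1$, so $e$ is non-negative on $(\frac12,1)$. This contradicts (\ref{sym}).

It follows that $e(\nu)$ is the number of prime closed geodesics of frequency $\nu$. By (\ref{mean}),
$$ r=\sum_\nu e(\nu)=2\Big[\frac{n+1}2\Big]. $$
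All iterates are good, so all Morse indices are congruent to $n-1$ modulo $2$ by Corollary 4.4. By (\ref{sym}) and (R2), the frequencies come in pairs $(1\pm\ep_l)/2$ with $0\le\ep_l<1$. The corresponding mean indices are $2(n-1)/(1\pm\ep_l)$. After $F$ is multiplied by $\pi$, the lengths are $2\pi/(1\pm\ep_l)$. This completes the proof of Theorem 1.2. \hfill\hb

\begin{thebibliography}{CHO}\small
\setlength{\itemsep}{0pt}

\bibitem[AbS]{AbS} A. Abbondandolo and M. Schwarz, On the Floer homology of cotangent bundles. {\it Comm. Pure Appl. Math.} 59 (2006).

\bibitem[AlP]{AlP} C. Allday and V. Puppe, {\it Cohomological Methods in Transformation Groups}. Cambridge Univ. Press, 1993.

\bibitem[Ano]{Ano} D. V. Anosov, Geodesics in Finsler geometry. {\it Proc. ICM (Vancouver, 1974)}, Vol. 2.

\bibitem[BaL]{BaL} V. Bangert and Y. Long, The existence of two closed geodesics on every Finsler 2-sphere. {\it Math. Ann.} 346 (2010).

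\bibitem[CaC]{CaC} G. Carlsson and R. Cohen, The cyclic groups and the free loop space. {\it Comment. Math. Helv.} 62 (1987).

\bibitem[CFO]{CFO} K. Cieliebak, U. Frauenfelder and A. Oancea, Rabinowitz Floer homology and symplectic homology. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 43 (2010).

\bibitem[CHO]{CHO} K. Cieliebak, N. Hingston and A. Oancea, Poincar\'e duality for loop spaces. arXiv:2008.13161.

\bibitem[CiO]{CiO} K. Cieliebak and A. Oancea, Symplectic homology and the Eilenberg--Steenrod axioms. {\it Algebr. Geom. Topol.} 18 (2018).

\bibitem[COS]{COS} K. Cieliebak, A. Oancea and E. Shelukhin, Resonances and string point invertibility for compact rank one symmetric spaces. arXiv:2608.04691.

\bibitem[CG1]{CG1} E. \c Cineli, V. Ginzburg and B. G\"urel, Closed orbits of dynamically convex Reeb flows: towards HZ- and multiplicity conjectures. arXiv:2410.13093.

\bibitem[CG2]{CG2} E. \c Cineli, V. Ginzburg and B. G\"urel, On the Hofer--Zehnder conjecture for Reeb flows without symmetry. arXiv:2611.17542.

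\bibitem[Coh]{Coh} R. Cohen, A model for the free loop space of a suspension. {\it Lecture Notes in Math.} 1286, Springer, 1987.

\bibitem[CJY]{CJY} R. Cohen, J. Jones and J. Yan, The loop homology algebra of spheres and projective spaces. {\it Progr. Math.} 215, Birkh\"auser, 2004.

\bibitem[CHP]{CHP} D. Cristofaro-Gardiner, M. Hutchings and D. Pomerleano, Torsion contact forms in three dimensions have two or infinitely many Reeb orbits. {\it Geom. Topol.} 23 (2019).

\bibitem[DoD]{DoD} G. Dong and H. Duan, Multiplicity and non-hyperbolicity of closed geodesics on pinched Finsler spheres. arXiv:2611.39404.

\bibitem[DuL]{DuL} H. Duan and Y. Long, Multiple closed geodesics on bumpy Finsler $n$-spheres. {\it J. Differential Equations} 233 (2007).

\bibitem[DLW]{DLW} H. Duan, Y. Long and W. Wang, The enhanced common index jump theorem for symplectic paths and non-hyperbolic closed geodesics on Finsler manifolds. {\it Calc. Var. PDE} 55 (2016).

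\bibitem[GiG]{GiG} V. Ginzburg and B. G\"urel, Hamiltonian pseudo-rotations of projective spaces. {\it Invent. Math.} 214 (2018).

\bibitem[GGM]{GGM} V. Ginzburg, B. G\"urel and L. Macarini, Multiplicity of closed Reeb orbits on prequantization bundles. {\it Israel J. Math.} 228 (2018).

\bibitem[GoX]{GoX} W. Gong and J. Xue, Floer homology in the cotangent bundle of a closed Finsler manifold and noncontractible periodic orbits. arXiv:1902.00912.

\bibitem[GoH]{GoH} M. Goresky and N. Hingston, Loop products and closed geodesics. {\it Duke Math. J.} 150 (2009).

\bibitem[HiR]{HiR} N. Hingston and H.-B. Rademacher, Resonance for loop homology of spheres. {\it J. Differential Geom.} 93 (2013).

\bibitem[HWZ]{HWZ} H. Hofer, K. Wysocki and E. Zehnder, Finite energy foliations of tight three-spheres and Hamiltonian dynamics. {\it Ann. of Math.} 157 (2003).

\bibitem[Kat]{Kat} A. Katok, Ergodic perturbations of degenerate integrable Hamiltonian systems. {\it Izv. Akad. Nauk SSSR Ser. Mat.} 37 (1973).

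\bibitem[KiS]{KiS} A. Kislev and E. Shelukhin, Bounds on spectral norms and barcodes. {\it Geom. Topol.} 25 (2021).

\bibitem[Lo1]{Lo1} Y. Long, {\it Index Theory for Symplectic Paths with Applications}. Birkh\"auser, 2002.

\bibitem[Lo2]{Lo2} Y. Long, Multiplicity and stability of closed geodesics on Finsler 2-spheres. {\it J. Eur. Math. Soc.} 8 (2006).

\bibitem[Men]{Men} L. Menichi, String topology for spheres. {\it Comment. Math. Helv.} 84 (2009).

\bibitem[Ra1]{Ra1} H.-B. Rademacher, On the average indices of closed geodesics. {\it J. Differential Geom.} 29 (1989).

\bibitem[Ra2]{Ra2} H.-B. Rademacher, {\it Morse-Theorie und geschlossene Geod\"atische}. Bonner Math. Schriften 229, 1992.

\bibitem[Ra3]{Ra3} H.-B. Rademacher, Existence of closed geodesics on positively curved Finsler manifolds. {\it Ergodic Theory Dynam. Systems} 27 (2007).

\bibitem[Ra4]{Ra4} H.-B. Rademacher, The second closed geodesic on Finsler spheres of dimension $n>2$. {\it Trans. Amer. Math. Soc.} 362 (2010).

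\bibitem[She]{She} E. Shelukhin, On the Hofer--Zehnder conjecture. {\it Ann. of Math.} 195 (2022).

\bibitem[Ueb]{Ueb} P. Uebele, Periodic Reeb flows and products in symplectic homology. {\it J. Symplectic Geom.} 17 (2019).

\bibitem[Wan]{Wan} W. Wang, On a conjecture of Anosov. {\it Adv. Math.} 230 (2012).

\bibitem[Zi1]{Zi1} W. Ziller, The free loop space of globally symmetric spaces. {\it Invent. Math.} 41 (1977).

\bibitem[Zi2]{Zi2} W. Ziller, Geometry of the Katok examples. {\it Ergodic Theory Dynam. Systems} 3 (1983).

\end{thebibliography}

\end{document}
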